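\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,left=2.8cm,right=2.8cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathscr{D}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[Spontaneous stochasticity for the Keller-Segel system]{Spontaneous stochasticity from smooth data for the Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Keller-Segel, Non-uniqueness, Regularization by noise, Zero-noise limit.}

\begin{document}

\begin{abstract}
We identify the zero-noise limit, beyond blow-up, of radial solutions to the parabolic-elliptic Keller-Segel system in $\R^3$. The solution issued from a Gaussian of critical mass blows up in finite time, and can then either disperse smoothly or feed a growing Dirac mass. An arbitrarily small linear multiplicative noise restores global pathwise uniqueness. When the noise is removed, the solution converges to a limit that is still random: each of the two continuations occurs with probability $1/2$. Up to the next singular time, the same holds on every ray of radially decreasing data.
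\end{abstract}

\maketitle

\section{Introduction}
The parabolic-elliptic Keller-Segel system \cite{JL} describes cells that diffuse while following a chemical of their own production, or Brownian particles moving in their own gravitational field. In $\R^3$ it reads
\begin{equation}\label{KS}
\partial_t c=\Delta c-\nabla\cdot(\chi\, vc),\qquad v=\nabla(-\Delta)^{-1}c,
\end{equation}
with \emph{sensitivity} $\chi\equiv1$. To perturb it, we also allow $\chi=e^W$ with $W$ in the space $\mathscr W$ of radial elements of $C^{1/4}_{loc}([0,\infty);C^2_b(\R^3))$. Initial data are taken in the set $\D$ of nonzero, nonnegative, radial Schwartz functions.

Such data may blow up in finite time, and we ask what the equation predicts afterwards. Since mass can accumulate at the origin, we work with measures. If $c$ is radial, then away from the origin \eqref{KS} becomes an equation for the \emph{mass function} $M(t,r):=\frac1{4\pi}c(t)(\overline{B_r})$:
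\begin{equation}\label{M}
\partial_tM=\mathcal N_\chi[M]:=M_{rr}-\frac2rM_r+\chi\frac{MM_r}{r^2},\qquad r>0.
\end{equation}

\begin{defi}\label{def}
A solution of \eqref{KS} on a time interval $I$ is a family of nonnegative radial measures whose mass function is bounded and continuous on $I\times(0,\infty)$ and satisfies \eqref{M} classically after the initial time. A sequence of solutions converges on $I$ if the mass functions converge locally uniformly on $I\times(0,\infty)$.
\end{defi}

We identify $c$ with $M$. Nothing is imposed at the origin, where $c(t)$ has an atom of mass $4\pi M(t,0^+)$. Growing atoms were described by Sire and Chavanis \cite{SC} and recently constructed by Fl\"uchter \cite{Flu}.

Luongo and Pappalettera \cite{LP} carried out the program of Jia and \v Sver\'ak \cite{JS} for \eqref{KS}, and proved non-uniqueness in supercritical Lebesgue spaces and in the critical Lorentz space, in dimensions $3$ to $9$. Their initial data have a singularity of order $|x|^{-2}$. This raises three questions. Can uniqueness be lost starting from smooth data? Does noise restore it? Which solutions are seen when the noise is small? The last two are basic problems in the theory of regularization by noise \cite{Fla}, modelled on the work of Bafico and Baldi \cite{BB} on scalar ODEs. A zero-noise limit that remains random is called \emph{spontaneously stochastic}. This is a precise form of the finite predictability horizon proposed by Lorenz \cite{Lo}.

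We answer the three questions for the equation with linear multiplicative noise,
\begin{equation}\label{SKS}
dc=\big(\Delta c-\nabla\cdot(vc)\big)\,dt+\eps\,c\circ dB,
\end{equation}
where $B$ is a real Brownian motion. As usual, $c$ solves \eqref{SKS} if $e^{-\eps B}c$ solves \eqref{KS} with $\chi=e^{\eps B}$. First, noise gives uniqueness through all singularities.

\begin{theorem}\label{thm:unique}
Let $c_0\in\D$ and $\eps>0$. Almost surely, \eqref{SKS} has exactly one solution $c^\eps$ on $[0,\infty)$ with initial datum $c_0$. It is adapted to $B$.
\end{theorem}

Our main result says that uniqueness fails for $\eps=0$, and that the randomness survives as $\eps\to0$.

\begin{theorem}\label{thm:main}
Let $\chi\equiv1$ and let $\varphi\in\D$ be nonincreasing in $|x|$. There is $m_*\in(0,\infty)$ such that the classical solution with datum $m\varphi$ is global if and only if $m<m_*$. Let $c_0:=m_*\varphi$, with blow-up time $T<\infty$.
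\begin{itemize}
\item[$i$)] There are two distinct global solutions $c^-,c^+$ with datum $c_0$. The first has no atoms, satisfies $c^-\le240|x|^{-2}$, and is smooth except at finitely many points $(t,0)$. The second has an atom for all $t>T$. For $t$ close to $T$ its mass is at least $\kappa\sqrt{t-T}$, with $\kappa>0$ universal.
\item[$ii$)] Let $T'\in(T,\infty]$ be the second singular time of $c^-$. There is a nondegenerate centered Gaussian variable $\Lambda$, depending only on $B|_{[0,T]}$, such that almost surely
\[
c^\eps\longrightarrow c^+\mathbf 1_{\{\Lambda>0\}}+c^-\mathbf 1_{\{\Lambda<0\}}\quad\text{on }[0,T'),\qquad\text{as }\eps\downarrow0 .
\]
In particular, the law of $c^\eps$ converges to $\frac12\delta_{c^-}+\frac12\delta_{c^+}$.
\item[$iii$)] If $r^2\varphi(r)$ is unimodal, for instance if $\varphi$ is a Gaussian, then $T'=\infty$.
\end{itemize}
\end{theorem}

The closest results we know concern mean curvature flow. Dirr, Luckhaus and Novaga \cite{DLN} and Souganidis and Yip \cite{SY} showed, for particular planar curves, that spatially constant noise selects the two extremal flows. In their examples the curves either are singular from the start or are brought into contact by an external force. Zero-noise limits have also been studied for linear transport \cite{CLP}, point vortices \cite{GRV} and lattice models \cite{MaMo}, and numerically for wave collapse \cite{Ru}. We are not aware of an earlier proof of spontaneous stochasticity for an unforced parabolic equation with smooth data. Part $i$) has precedents for the nonlinear heat equation in the threshold solutions of \cite{GV} and the multiple continuations of \cite{FM}.

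The solutions $c^-$ and $c^+$ are defined for every datum in $\D$, as those with the smallest and the largest mass function (Corollary~\ref{cor:extremal}). Part $ii$) follows from a deterministic selection principle, which covers every radially decreasing blow-up and perturbations of both the sensitivity and the datum.

\begin{theorem}\label{thm:select}
Let $c_0\in\D$ be nonincreasing, and suppose that for $\chi\equiv1$ it blows up at $T<\infty$. There exist $T'>T$ and a positive linear functional $\Lambda(W,g)$ of $W\in\mathscr W$ and radial $g\in C_b^\infty(\R^3)$, with
\[
\Lambda(1,0)=\Lambda(0,1)=1,\qquad |\Lambda(W,g)|\le\|W\|_{L^\infty([0,T]\times\R^3)}+\|g\|_{L^\infty},
\]
such that the following holds. If $\pm\Lambda(W,g)>0$, then any global solutions with sensitivity $e^{\eps W}$ and datum $e^{\eps g}c_0$ converge to $c^\pm$ on $[0,T')$ as $\eps\downarrow0$.
\end{theorem}

\subsection{Overview of the arguments}

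\subsubsection{Blow-up forces collapse of larger solutions}
Mass functions need not remain ordered after a blow-up. We show that they do if the sensitivities are strictly ordered, because the larger solution forms an atom before the smaller one blows up, and comparison always holds in the presence of an atom. This plays the role of the complete blow-up theorem of Baras and Cohen \cite{BC}. Non-uniqueness can therefore occur for only countably many members of a strictly increasing family, and the Cameron-Martin theorem gives Theorem~\ref{thm:unique}.

\subsubsection{Construction of the non-uniqueness}
The mechanism differs from the spectral instability of \cite{LP}. An atom of mass $\mu$ in a background of density $a/t$ grows formally according to $\dot\mu=a\mu/t$. It outruns the self-similar rate $\sqrt t$ when $a>1/2$, and then an arbitrarily small atom has a macroscopic effect. We prove that this happens above the profile $\frac9{10}|x|^{-2}$, and that every radially decreasing blow-up leaves a larger profile. So $c^+$ always has an atom. At the threshold $c^-$ has none, being a limit of global classical solutions.

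\subsubsection{The zero-noise limit}
We linearize along the blow-up solution and divide by a positive solution of the linearized equation. By the Harnack inequality the quotient has a limit $\Lambda$ at the singular point; the idea comes from the theory of exponential separation, see \cite{HPS}. No spectral information is needed. A barrier then turns the sign of $\Lambda$ into a comparison that persists after time $T$.

\subsubsection{Final remarks}
By Theorem~\ref{thm:select}, the limit law is the same for every random pair $(W,g)$ whose law is symmetric and does not charge $\{\Lambda=0\}$.

The solution $c^+$ is not a mild solution in the sense of \cite{LP}, but it cannot be discarded. For $m>m_*$ every solution with datum $m\varphi$ develops an atom, and these solutions converge to $c^+$ as $m\downarrow m_*$. Since the limit as $m\uparrow m_*$ is $c^-$, no rule for continuing solutions depends continuously on the data.

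Radial symmetry, of the perturbations as well as of the data, is used throughout. We prove nothing about non-radial noise or about other dimensions.

\section{ODE analysis}\label{sec:ODE}
This section contains the two quantitative facts behind the growth of the atom: a lower bound on the tail of blow-up profiles, and an expanding subsolution with a smaller tail. Here $\chi\equiv1$. We write $a\lesssim b$ for $a\le Cb$.

\subsection{Tails of the blow-up profiles}
We use the following theorem of Chabi and Souplet, which builds on \cite{GMS,SW}.

\begin{theorem}[{\cite[Theorem 2.1 and Proposition 5.1]{CS}}]\label{thm:CS}
Let $c_0\in\D$ be nonincreasing, with blow-up time $T<\infty$. Then $c(t)$ is nonincreasing in $|x|$. There is a positive backward self-similar solution $(T-t)^{-1}U(|x|/\sqrt{T-t})$, with $\xi^2U(\xi)\to L\in(0,\infty)$ as $\xi\to\infty$, whose ratio to $c$ tends to $1$ as $(t,x)\to(T,0)$. Moreover $|x|^2c(T,x)\to L$ as $x\to0$, and
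\begin{equation}\label{typeI}
1\lesssim(T-t+|x|^2)\,c(t,x)\lesssim1\qquad\text{on }[T/2,T)\times B_1 .
\end{equation}
\end{theorem}

In particular $U$ is nonincreasing.

\begin{prop}\label{prop:tail}
In Theorem~\ref{thm:CS} one has $L>9/10$.
\end{prop}
\begin{proof}
Let dots denote derivatives in $s:=\log\xi$, and put
\[
\omega:=\frac{\xi^2}2,\qquad z:=\frac1{2\xi}\int_0^\xi U(\rho)\rho^2\,d\rho,\qquad\zeta:=\omega U .
\]
The self-similar solution has mass function $2rz$, so \eqref{M} gives $\dot z=\zeta-z$ and $\dot\zeta=2(1-z)\zeta+\omega\dot z$. Hence
\begin{align}
\ddot z&=(1-2z+\omega)\dot z+2z(1-z),\label{z}\\
\ddot\zeta&=(2-2z+\omega)\dot\zeta+(\omega-2\zeta)\dot z.\label{zeta}
\end{align}
Both $z$ and $\zeta$ are positive, tend to $0$ at $-\infty$, and tend to $\ell:=L/2$ at $+\infty$. Both $z/\omega$ and $\zeta/\omega$ are nonincreasing. Suppose by contradiction that $\ell\le9/20$, and set $q:=-\dot z=z-\zeta$.

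\emph{Step 1: the last crossing of $z=1$.}
Let $(s_1,\infty)$ be the maximal half-line on which $z<1$. If $\dot z\ge0$ at one of its points, then $\dot z>0$ afterwards by \eqref{z}. Then $\dot\zeta\ge2(1-\ell)\zeta$, which is impossible. So $q>0$ on $(s_1,\infty)$. It follows that $s_1$ is finite and $z(s_1)=1$. Also $q(s_1)>0$, since $z\not\equiv1$, and thus $\dot\zeta(s_1)<0$.

Suppose that $\dot\zeta\le0$ and $\omega>2\zeta$ at some $s\ge s_1$. By \eqref{zeta} both conditions persist and $\ddot\zeta<0$ from then on, contradicting $\zeta>0$. Therefore $\dot\zeta$ has a first zero $s_*>s_1$, and $\omega_*\le2\zeta_*$, where stars denote values at $s_*$. The set $\{\omega\le2\zeta\}$ is a half-line $(-\infty,\bar s]$. We have $\dot\zeta\ge0$ on $[s_*,\bar s]$ by \eqref{zeta}, and $\dot\zeta>0$ after $\bar s$. Hence $\zeta_*\le\ell\le9/20$. With $a:=1-z_*$, the identity $\dot\zeta(s_*)=0$ reads $\omega_*q_*=2a\zeta_*$. Thus
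\[
a\le q_*,\qquad a+q_*=1-\zeta_*\ge11/20 .
\]

\emph{Step 2: $\omega(s_1)<1/3$ and $q(s_1)>9/20$.}
On $[s_1,s_*]$ we have $\zeta\ge\zeta_*$ and $\dot q=-q-\dot\zeta\ge-q$. So $\omega q^2$ is nondecreasing there, and at most $2a\zeta_*q_*$. Parametrize this arc by $x:=z-z_*\in[0,a]$. Then $dq/dx=1-\sigma$, where
\[
\sigma:=\frac{d\zeta}{dz}=\omega-\frac{2(a-x)\zeta}q\le2\zeta_*\frac{aq_*-(a-x)q}{q^2},\qquad\sigma|_{x=0}=0 .
\]
As long as $\sigma\le1/3$ we have $q\ge q_*+2x/3$. Since $x\le q_*$, this gives
\[
\sigma\le\frac9{10}\,\frac{xq_*}{(q_*+2x/3)^2}\le\frac9{10}\cdot\frac9{25}<\frac13 .
\]
So these bounds hold up to $x=a$. There $\sigma=\omega(s_1)$, and $q(s_1)\ge q_*+\frac23a\ge\frac56(q_*+a)\ge\frac{11}{24}>\frac9{20}$.

\emph{Step 3: the previous crossing.}
Let $(s_0,s_1)$ be the maximal interval ending at $s_1$ on which $z>1$. We claim that $\dot z(s_0)\le1$. By \eqref{z}, the function $j:=\dot z-2z+z^2$ solves
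\[
\dot j=(\omega-1)j+z\big(\omega(2-z)-z\big).
\]
For $s\le s_0$ we have $\omega<1/3$ and $z/\omega\ge1/\omega(s_0)>3$. So $\dot j<0$ wherever $j\ge0$. Since $j(-\infty)=0$, we get $j(s_0)\le0$, which is the claim.

\emph{Step 4: conclusion.}
By \eqref{z}, on $(s_0,s_1)$ the function $y:=z-1$ increases to a single maximum and then decreases. Let $p(y)$ and $q(y)$ be its speeds on the way up and on the way down. Since $\omega<1/3$,
\[
\frac{dq}{dy}\ge\frac23+2y-\frac{2y(1+y)}q,\qquad-\frac{dp}{dy}\ge\frac23+2y+\frac{2y(1+y)}p .
\]
As long as $q\ge9/20$, the first inequality gives $q(y)\ge q(0)+y\big(\frac23-\frac{11}9y-\frac{40}{27}y^2\big)$. The bracket is nonnegative for $y\le3/8$. Hence $y$ reaches $3/8$, and $q(3/8)>9/20$. The energy $\frac12\dot y^2+y^2+\frac23y^3$ decreases on $(s_0,s_1)$, so $p(3/8)>9/20$ as well. Finally $p\le p(0)\le1$, and the second inequality yields
\[
1\ge p(0)>\frac9{20}+\int_0^{3/8}\Big(\frac23+4y+2y^2\Big)dy=\frac9{20}+\frac{145}{256}>1 .\qedhere
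\]
\end{proof}

\subsection{An expanding subsolution with an atom}
\begin{lemma}\label{lem:sub}
There is $F\in C^\infty([0,\infty))$, with $F(0)>0$ and $F(\xi)/\xi\to9/10$ as $\xi\to\infty$, such that $\sqrt t\,F(r/\sqrt t)$ is a subsolution of \eqref{M}.
\end{lemma}
\begin{proof}
We need $\mathcal E[F]:=F''-2F'/\xi+FF'/\xi^2+(\xi F'-F)/2\ge0$. Set
\[
x:=\frac{48}{48+5\xi^2}\in(0,1],\qquad F_0:=\frac3{32}\,\xi^3\Big(x+\frac45x^2\Big),
\]
so that $F_0/\xi\to9/10$. We have
\[
\Big(\partial_\xi^2+\frac4\xi\partial_\xi\Big)x^k=\frac5{48}\big((4k^2-6k)x^{k+1}-4k(k+1)x^{k+2}\big),\qquad\xi\partial_\xi x^k=-2kx^k(1-x).
\]
These identities give, with exact decimals,
\[
\mathcal E[F_0]=\frac5{512}\,\xi^3x^2\big(0.82+12.36\,x-15.456\,x^2+2.304\,x^3\big).
\]
The cubic is concave on $[0,1]$ and equals $0.82$ and $0.028$ at the endpoints. So $\mathcal E[F_0]>0$ for $\xi>0$.

Let $F:=F_0+\mu\psi$, where $\psi\in C_c^\infty([0,\infty))$ equals $1$ near $0$. Near the origin $\mathcal E[F]=\mathcal E[F_0]+\mu(F_0'/\xi^2-1/2)$. Since $F_0'/\xi^2\to81/160>1/2$, this is positive on a neighborhood independent of $\mu>0$. On the rest of the support of $\psi$ we have $\mathcal E[F]>0$ if $\mu$ is small.
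\end{proof}

\section{Comparison principles and uniqueness by noise}\label{sec:comp}
In this section the sensitivity is arbitrary and the data need not be monotone. We collect the basic properties of solutions, show that a strict ordering survives blow-up, and deduce Theorem~\ref{thm:unique}.

\subsection{Existence and comparison}
The operator $\nabla(-\Delta)^{-1}$ maps $X:=L^1\cap C_0(\R^3)$ into $C_b$. Duhamel's formula therefore gives, for $c_0\in\D$, a maximal solution $c\in C([0,T);X)$, which we call \emph{classical}. It is positive for $t>0$. By the implicit function theorem, its restriction to a compact subinterval of $[0,T)$ is a $C^1$ function of $(c_0,\chi)\in X\times C_b$. If $M\lesssim r^3$ up to a finite time, then $v$, and hence $c$, stays bounded. So $M/r^3$ is unbounded if $T<\infty$.

For $r\ge r_0>0$, \eqref{M} is a heat equation with bounded drift. By interior estimates, $M_r$ is bounded and H\"older continuous there on compact intervals of positive times, with norms controlled by those of $M$ in $L^\infty$ and of $\log\chi$ in $\mathscr W$. Likewise, a bounded sequence of solutions has a subsequence converging to a solution, provided that the data converge in $C^2$ and the functions $\log\chi$ are bounded in $\mathscr W$ and converge locally uniformly. We refer to this as \emph{compactness}.

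Global solutions exist for every $c_0\in\D$. Indeed, multiply $v$ in \eqref{KS} by a radial cutoff that vanishes on $B_{1/k}$ and equals $1$ outside $B_{2/k}$. The drift is then bounded, so the solutions are global, and the same estimates let us send $k\to\infty$.

Below, sub- and supersolutions are continuous, of class $C^{1,2}$ after the initial time, and bounded in absolute value by $C(1+r)$.

\begin{lemma}\label{lem:comp}
Let $R\in(0,\infty]$. Let $\underline M$ be a subsolution and $\overline M\ge0$ a supersolution of \eqref{M} for $t_0\le t\le t_1$, $0<r\le R$. Suppose that $\underline M\le\overline M$ at $t=t_0$ and, if $R<\infty$, at $r=R$. Then $\underline M\le\overline M$, provided that one of the following holds for small $r$, uniformly in $t$:
\[
\text{(a)}\quad\underline M\le Cr^3;\qquad\qquad\text{(b)}\quad\max(\underline M,\overline M)\ge\mu>0 .
\]
\end{lemma}
\begin{proof}
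Let $E:=(\underline M-\overline M)_+$, extended by zero for $r>R$, and $\Theta:=(\underline M+\overline M)/2$. By Kato's inequality, $E_t\le E_{rr}-\frac2rE_r+\chi r^{-2}(\Theta E)_r$ in distributions. Hence
\[
\frac d{dt}\int_0^\infty\phi E\,dr\le\int_0^\infty E\Big[\phi''+\Big(\frac{2\phi}r\Big)'-\Theta\,\partial_r\Big(\frac{\chi\phi}{r^2}\Big)\Big]dr ,
\]
where we take $\phi=re^{-r}$ in case (a) and $\phi=r^4e^{-r}$ in case (b). A cutoff at $r=0$ leaves no error, because $E=O(r^3)$ in the first case and $E$ is bounded in the second.

In case (a), $\phi''+(2\phi/r)'=(r-4)e^{-r}$, and $0\le\Theta\lesssim\min(r^3,1+r)$ where $E>0$. In case (b), $\Theta\ge\mu/2$ where $E>0$ and $r$ is small. The bracket is then at most $Cr^2-r/C$, hence negative near $0$. In both cases the bracket is at most $C\phi$ on $\{E>0\}$, and Gr\"onwall's lemma gives $E=0$.
\end{proof}

\begin{cor}\label{cor:basic}
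Let $M$ be a solution on $[t_0,t_1]$. Then $M(t_0,0^+)\le M\le M(t_0,\infty)$. If $M(t_0,0^+)>0$, or if $c$ is a bounded function on $[t_0,t_1]\times\R^3$, then $M$ is the only solution on $[t_0,t_1]$ with datum $M(t_0)$.
\end{cor}
\begin{proof}
Constants solve \eqref{M}, so case (b) gives the bounds, and then uniqueness in the presence of an atom. If $c$ is bounded, any other solution lies above $M$ by (a). It lies below the supersolution $M+\delta e^{Kt}$, $K:=\|\chi c\|_{L^\infty}$, for every $\delta>0$ by (b).
\end{proof}

We will also use the functions
\begin{equation}\label{Sb}
S_b(r):=\frac{2r^3}{b+r^2},\qquad\mathcal N_1[S_b]=-\frac{8br^3}{(b+r^2)^3},\qquad b>0,
\end{equation}
which are supersolutions whenever $\chi\le1$.

\subsection{Comparison beyond blow-up}
Note that if $M$ has sensitivity $\chi$, then $\theta M$ has sensitivity $\chi/\theta$. Since $MM_r\ge0$, a solution is a subsolution for every larger sensitivity.

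\begin{lemma}\label{lem:collapse}
Let $M_1,M_2$ be solutions on $[t_0,T_1]$ with sensitivities $\chi_1,\chi_2$. Suppose that $M_1$ is classical on $[t_0,T_1)$ and blows up at $T_1$, that $\chi_1(T_1,0)<\chi_2(T_1,0)$, and that $M_1\le M_2$ on $[t_0,T_1)\times(0,R]$ for some $R>0$. Then $M_2$ has an atom at some time before $T_1$.
\end{lemma}
\begin{proof}
Increase $t_0$, decrease $R$, and multiply both solutions by the same constant, so that $\chi_1\le1$ and $\chi_2\ge\theta^{-3}$ on $[t_0,T_1]\times[0,R]$ for some $\theta\in(2/3,1)$.

\emph{Step 1: time shifts.}
The density of $M_1$ is positive and continuous near $t_0$, and $M_1(\cdot,R)$ is positive and uniformly continuous. So there is a small $\sigma_0>0$ such that $\theta M_1(t+\sigma,r)\le M_1(t,r)$ for $\sigma\in[0,2\sigma_0]$, whenever $t=t_0$ or $r=R$. The left-hand side is a subsolution for $\chi_2$. By Lemma~\ref{lem:comp}(a) it stays below $M_2$ for $r\le R$ and $t+\sigma<T_1$. Hence, for $t\in I:=[T_1-2\sigma_0,T_1-\sigma_0]$ and $r\le R$,
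\[
M_2(t,r)\ge\theta\,\Sigma(r),\qquad\Sigma(r):=\sup_{T_1-\sigma_0\le t'<T_1}M_1(t',r).
\]

\emph{Step 2: $\Sigma(\rho)\ge2\theta\rho$ for all small $\rho$.}
Take $b=(\theta^{-1}-1)\rho^2$ in \eqref{Sb}. Then $S_b(\rho)=2\theta\rho$. If $\rho$ is small, $S_b\ge2\theta r^3/\rho^2\ge M_1(T_1-\sigma_0)$ on $(0,\rho]$. If we had $\Sigma(\rho)<2\theta\rho$, Lemma~\ref{lem:comp}(a) would give $M_1\le S_b$ on $(0,\rho]$ up to time $T_1$, and there would be no blow-up.

\emph{Step 3: formation of the atom.}
Suppose that $\chi_2M_2\ge(2+\eta)r$ on $[t_1,t_2]\times(0,r_0]$, with $\eta\in(0,1)$ and $r_0\le1$. Then $M_2$ is a supersolution of $u_t=u_{rr}+\frac\eta ru_r$ there. This equation has the solution
\[
u_\eta:=r^{1-\eta}\big(r^2+2(3-\eta)(t-t_1)\big),
\]
which vanishes at $r=0$, is at most $r$ at time $t_1$, and is bounded uniformly in $\eta$. The maximum principle gives $M_2\ge\kappa u_\eta$, with $\kappa>0$ independent of $\eta$.

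By Steps 1 and 2, this applies on $I$ with $\eta=2/\theta-2$. So $M_2/r\to\infty$ as $r\to0$, uniformly on the second half $[t_1,t_2]$ of $I$. On that half, with a smaller $r_0$, it therefore applies for all $\eta<1$. Letting $\eta\uparrow1$ we obtain $M_2(t,0^+)\ge4\kappa(t-t_1)$.
\end{proof}

\begin{prop}\label{prop:strict}
Let $M_1,M_2$ be solutions on $[t_0,t_1]$, with $M_1$ classical near $t_0$ and $\chi_1(t,0)<\chi_2(t,0)$ for $t>t_0$. Let $h(t,r)$ be smooth and bounded, and vanish for $r\le r_0$, where $r_0>0$. If $M_1-h$ is a subsolution for $\chi_2$ and lies below $M_2$ at time $t_0$, then $M_1-h\le M_2$ on $[t_0,t_1]$.
\end{prop}
\begin{proof}
Lemma~\ref{lem:comp}(a) gives the inequality as long as $M_1$ is classical. If $M_1$ blows up at $T_1\le t_1$, then $M_2$ has an atom at an earlier time by Lemma~\ref{lem:collapse}. The atom persists by Corollary~\ref{cor:basic}, and Lemma~\ref{lem:comp}(b) applies from that time on.
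\end{proof}

\begin{cor}\label{cor:extremal}
Given $c_0\in\D$ and $\chi$, there are global solutions $M^\pm$ with datum $c_0$ such that every solution with this datum, on any interval $[0,t]$, satisfies $M^-\le M\le M^+$. Any global solutions with datum $c_0$ and sensitivity $\theta\chi$ increase to $M^-$ as $\theta\uparrow1$ and decrease to $M^+$ as $\theta\downarrow1$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:strict} with $h=0$, solutions corresponding to different values of $\theta$ are ordered. The two monotone limits are solutions by compactness.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}
For a path $\beta\in C^{1/4}_{loc}([0,\infty))$, let $M^\pm[\beta]$ be the extremal solutions with sensitivity $e^{\eps\beta}$. By extremality, $M^\pm[\beta](t,r)$ depends only on $\beta|_{[0,t]}$. By compactness it is semicontinuous under uniform convergence on bounded subsets of $C^{1/4}([0,t])$. Hence $M^\pm[B]$ are adapted, and $\mathcal A:=\{\beta:M^-[\beta]\ne M^+[\beta]\}$ is measurable.

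Let $k(t):=\min(t,1)$ and
\[
J^\pm(s):=\int_0^\infty\!\!\int_0^\infty e^{-t-r}M^\pm[\beta+sk]\,dr\,dt .
\]
Proposition~\ref{prop:strict} gives $J^+(s)\le J^-(s')$ for $s<s'$. The intervals $(J^-(s),J^+(s))$ are therefore disjoint, so $\beta+sk\in\mathcal A$ for at most countably many $s$. By Fubini's theorem, $\mathbb P(B+sk\in\mathcal A)=0$ for some $s$. By the Cameron-Martin theorem, $\mathbb P(B\in\mathcal A)=0$.\qed

\section{Construction of the two continuations}\label{sec:two}
Throughout this section $\chi\equiv1$. We first describe $M^+$ and $M^-$ for a nonincreasing $c_0\in\D$ that blows up at $T<\infty$, and then turn to threshold data. Let $M^\theta$ be a global solution with datum $\theta c_0$, and let $T_\theta$ be its blow-up time. Since $M^\theta/\theta$ has datum $c_0$ and sensitivity $\theta$, the functions $M^\theta$ increase with $\theta$ and converge to $M^\pm$ as $\theta\to1^\pm$. In particular $T_\theta$ is nonincreasing.

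\subsection{The maximal solution}
\begin{prop}\label{prop:max}
For $t>T$ close to $T$ we have $M^+(t,0^+)\ge F(0)\sqrt{t-T}$, with $F$ as in Lemma~\ref{lem:sub}.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:CS} and Proposition~\ref{prop:tail}, $M^+(T,r)>\frac9{10}r$ on some interval $(0,R]$. The subsolution $\underline M:=\sqrt{t-T}\,F(r/\sqrt{t-T})$ equals $\frac9{10}r$ at time $T$. By continuity, $\underline M(t,R)\le M^+(t,R)$ on some interval $[T,T+\delta]$.

Let $\theta>1$. Then $M^\theta\ge M^+$, and $M^\theta$ has an atom at time $T$ by Lemma~\ref{lem:collapse}, applied to $M^+$ and $M^\theta/\theta$. Lemma~\ref{lem:comp}(b) gives $M^\theta\ge\underline M$ on $[T,T+\delta]\times(0,R]$. Now let $\theta\downarrow1$.
\end{proof}

\subsection{The minimal solution}
We use intersection comparison, in the manner of \cite{FMP,MaMe} for the nonlinear heat equation. For a classical solution, $w:=M/r^3$ is a radial solution of
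\begin{equation}\label{w}
w_t=\Delta w+rww_r+3w^2\qquad\text{in }\R^5 .
\end{equation}
This equation has the singular steady state $2r^{-2}$ and the regular steady states $q_a(r)=aq_1(\sqrt a\,r)$, with $q_a(0)=a$. They are the isothermal spheres: $q_1$ decreases, $r^3q_1$ increases, $q_a\to2r^{-2}$ in $C^1_{loc}(0,\infty)$ as $a\to\infty$, and $q_1-2r^{-2}$ changes sign infinitely often. See \cite[Chapter IV]{Ch}, and also \cite[Section 2]{LP}.

The difference of $w$ and a steady state solves a linear parabolic equation. Suppose it does not vanish on the boundary of a ball, or of an annulus in the singular case. By \cite{An,CP}, its number of zeros in $r$ is then finite after the initial time, at most the initial number of sign changes, and nonincreasing. It drops whenever there is a multiple zero, and a zero at $r=0$ counts as multiple.

\begin{prop}\label{prop:min}
Let $T^*:=\lim_{\theta\uparrow1}T_\theta\ge T$. If $T^*=T$, then $c^-$ has an atom for all $t>T$. If $T^*>T$, then $c^-$ is bounded and smooth near all but finitely many times in $[0,T^*)$. If in addition $r^2c_0(r)$ is unimodal, the only exceptional time is $T$.
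\end{prop}
\begin{proof}
If $\theta<1$ and $T_\theta<\infty$, then $M^-$ has an atom before $T_\theta$ by Lemma~\ref{lem:collapse}. This proves the first claim. For $t<T_\theta$, put $w^\theta:=M^\theta/r^3$ and $A^\theta(t):=w^\theta(t,0)=\max w^\theta(t)$. By \eqref{w}, $(1/A^\theta)'\ge-3$.

\emph{Step 1: counting intersections.}
The function $M(t)-2r$ is negative for small and for large $r$, locally uniformly in $t<T$. Choose $t_0\in(0,T)$ at which its zeros are simple, and let $N$ be their number. If $r^2c_0$ is unimodal, the derivative $r^2c_0-2$ of $M(0)-2r$ changes sign at most twice, so $N\le2$.

For $\theta$ close to $1$ and $a$ large, both $w^\theta(t_0)-2r^{-2}$ and $w^\theta(t_0)-q_a$ have exactly $N$ zeros. Indeed, they are negative near $0$ and near infinity by the monotonicity of $q_a$ and of $r^3q_a$, and in between we have $C^1$ convergence. At a fixed large radius they stay negative for all times. Consequently $w^\theta(t)-2r^{-2}$ has at most $N$ zeros for $t\ge t_0$. Also, $A^\theta$ takes each large value at most $N$ times.

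\emph{Step 2: $A^\theta$ cannot stall.}
On $J(t):=[t,t+1/(6A^\theta(t))]$ we have $A^\theta\le2A^\theta(t)$. We claim that there is $\delta>0$, independent of $\theta$, such that $1/A^\theta$ oscillates by at least $\delta|J(t)|$ on $J(t)$ whenever $A^\theta(t)$ is large enough.

Otherwise there are $\theta_j,t_j$ with $A_j:=A^{\theta_j}(t_j)\to\infty$ for which the functions $A_j^{-1}w^{\theta_j}(t_j+t/A_j,r/\sqrt{A_j})$ tend to $1$ at $r=0$, uniformly for $t\in[0,1/6]$. They are bounded by $2$. So a subsequence converges locally on $(0,1/6)\times\R^5$ to a solution $w_\infty$ of \eqref{w} with $w_\infty(t,0)\equiv1$. If $w_\infty\ne q_1$ at some point $(t,R)$, the number of zeros of $w_\infty-q_1$ in $[0,R]$ would drop at every time near $t$, which is impossible. So $w_\infty\equiv q_1$. But $q_1$ crosses $2r^{-2}$ more than $N$ times, contradicting Step 1.

\emph{Step 3: conclusion.}
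Let $a$ be large and let $A^\theta>a$ on a compact interval $I$. By Step 1, the total variation of $1/A^\theta$ on $I$ is at most $N/a$. Covering $I$ by consecutive intervals $J(t)$ and using Step 2, we get $|I|\le C/a$. The same bound holds with $A^\theta$ replaced by $A^-:=\sup_{\theta<1}A^\theta$, because the open sets $\{A^\theta>a\}$ increase with $\theta$.

Suppose that $A^-$ is unbounded near $k$ distinct times in $[0,T^*)$. For $a$ large, there are times before, between and after them at which $A^-\le a$. For $\theta$ close to $1$, the function $A^\theta$ then takes the value $a+1$ at least $2k$ times. Hence $k\le N/2$. Near any other time the densities of $M^\theta$, which are at most $3A^-$, are uniformly bounded, and so $c^-$ is bounded and smooth.
\end{proof}

\subsection{The threshold}
\begin{prop}\label{prop:threshold}
Every global classical solution satisfies $M\le80r$. For $\varphi\in\D$, the set of $m>0$ for which $m\varphi$ has a global classical solution is an interval $(0,m_*)$, with $0<m_*<\infty$.
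\end{prop}
\begin{proof}
\emph{Step 1.} Let $M$ be global and classical. We use the standard moment method, with $I(t):=\int_0^\infty re^{-r}M\,dr$. By $4M\le M^2/(4r^2)+16r^2$ and the Cauchy-Schwarz inequality,
\[
I'=\int_0^\infty e^{-r}\Big((r-4)M+\frac{1+r}{2r^2}M^2\Big)dr\ge\frac14\int_0^\infty e^{-r}\frac{M^2}{r^2}\,dr-32\ge\frac{I^2}{96}-32 .
\]
Hence $I\le56$, and $M(t,1)\le eI/2\le80$. The scaling $M\mapsto\lambda^{-1}M(\lambda^2t,\lambda r)$ gives $M\le80r$.

\emph{Step 2: $M\le r$ after a finite time.}
This inequality always holds for $r\ge\sup M$. So it suffices to prove the following, with a universal $C$: if it holds for $r\ge\rho$ and $t\ge t_0$, then it holds for $r\ge\rho/2$ and $t\ge t_0+C\rho^2$. By scaling let $\rho=1$.

Fix a smooth $b(r)\ge1/r$, equal to $80/r$ on $(0,1]$ and to $1/r$ on $[2,\infty)$. Then $M$ is a subsolution of $u_t=u_{rr}+(b-2/r)u_r$. Let $H$ be an increasing steady state of this equation with $H(1/640)=0$. It grows quadratically, so we can fix $R>2$ with $RH(1)/H(R)\le1/8$. On $[1/640,R]$, the subsolution $M-1/8-RH/H(R)$ is at most $80R$, and it is nonpositive at both endpoints. After a universal time it is therefore at most $1/4$. From then on $M(t,r)\le M(t,1)\le1/2\le r$ for $r\in[1/2,1]$.

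\emph{Step 3.}
Let $m\varphi$ have a global classical solution. By Step 2 and continuous dependence, for $m'$ near $m$ the solution with datum $m'\varphi$ satisfies $M\le\min(\frac32r,Cr^3)\le S_b$ at some time, for $b$ small. It is then global by Lemma~\ref{lem:comp}(a). So the set in the statement is open. It is an interval by comparison. It contains all small $m$, for which $M(0)\le S_1$, and it is bounded by Step 1.
\end{proof}

\section{Selection procedure}\label{sec:select}
Let $c_0$ be as in Theorem~\ref{thm:select}, and let $c$, $M$ and $w=M/r^3$ refer to its classical solution with $\chi\equiv1$. We first construct $\Lambda$ from the linearized equation, and then prove Theorems~\ref{thm:select} and~\ref{thm:main}.

\subsection{The linearized equation at the singular point}
Let $\mathcal LY:=Y_{rr}-\frac2rY_r+r^{-2}(MY)_r$. Under the substitution $Y=r^3y$, the equation $Y_t=\mathcal LY$ becomes
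\begin{equation}\label{lin}
y_t=\Delta y+rwy_r+Vy\quad\text{in }\R^5,\qquad V:=3w+c .
\end{equation}
So the maximum principle holds on $[0,t]$, for $t<T$, in the class $|Y|\lesssim\min(r^3,1)$.

Let $P$ solve $P_t=\mathcal LP$ with $P(0)=M(0)$. Since $(\partial_t-\mathcal L)(P-M)=Mc$, we have $P\ge M$. For the same reason,
\begin{equation}\label{source}
(\partial_t-\mathcal L)Y=fMc,\quad Y(0)=0\qquad\Longrightarrow\qquad|Y|\le\|f\|_{L^\infty}(P-M).
\end{equation}
We write $Q_R:=[T-R^2,T)\times\{r\le R\}$.

\begin{lemma}\label{lem:ratio}
For every $R>0$, the function $P$ is bounded on $[0,T)\times[R,\infty)$. If $Y_t=\mathcal LY$ and $|Y|\lesssim P$ in some $Q_R$, then $Y/P$ has a limit as $(t,r)\to(T,0)$.
\end{lemma}
\begin{proof}
Let $p:=P/r^3$ and $\varrho^2:=T-t+r^2$. By \eqref{typeI}, and since $c\le3w\lesssim r^{-3}$, there is $C_*\ge1$ such that for $t\ge T/2$
\begin{equation}\label{coef}
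0\le rw\le C_*/\varrho,\qquad0\le V\le C_*/\varrho^2,\qquad p(t,0)\ge w(t,0)\gtrsim(T-t)^{-1}.
\end{equation}

\emph{Step 1: an upper bound.}
Let $s=T-R^2\ge T/2$ and $K:=2C_*+1$. Set $D:=T-t+r^2/(4K(K+1))$ and $f:=(R^2/D)^K$. Then $f_t=Kf/D$, $\Delta f\le f/D$, $f_r\le0$ and $V\le C_*/D$. Hence
\[
(\partial_t-\Delta-rw\partial_r-V)(1+f)\ge C_*\frac{f-1}D\ge-\frac{C_*}{R^2}.
\]
So $e^{C_*(t-s)/R^2}(1+f)$ is a supersolution of \eqref{lin}. With $C$ independent of $R$, we obtain
\begin{equation}\label{upper}
p(t,r)\le C\|p(T-R^2)\|_{L^\infty}\qquad\text{if }t\ge T-R^2\text{ and }\varrho\ge R/2 .
\end{equation}
In particular $P$ is bounded up to time $T$ at each fixed radius. The maximum principle outside that radius gives the first claim.

\emph{Step 2: good scales.}
Let $K_0:=\sqrt{2C_*}$. The maximum of $p(t)$ is attained, since $p(t)\lesssim r^{-3}$. We claim that there are $t_j=T-R_j^2\to T$ at which it is attained at some $r_j\le K_0R_j$. Otherwise $V\le1/(2(T-t))$ at all maximum points for $t$ near $T$. This would give $\|p(t)\|_{L^\infty}\lesssim(T-t)^{-1/2}$, contrary to \eqref{coef}.

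\emph{Step 3: decay of the oscillation.}
Let $y:=Y/r^3$, and let $\lambda_-$ and $\lambda_+$ be the infimum and supremum of $y/p$ on $Q_{2K_0R_j}$. The functions $\lambda_+p-y$ and $y-\lambda_-p$ are nonnegative solutions of \eqref{lin} there. One of them, call it $u$, satisfies $u(t_j,r_j)\ge\frac12(\lambda_+-\lambda_-)\|p(t_j)\|_{L^\infty}$.

After parabolic rescaling by $R_j$, the coefficients of \eqref{lin} are bounded uniformly in $j$ outside $Q_{R_j/4}$. The parabolic boundary $\Gamma_j$ of $Q_{R_j/2}$ lies at times at least $t_j+\frac34R_j^2$. A bounded number of applications of the interior Harnack inequality in $Q_{2K_0R_j}\setminus Q_{R_j/4}$ gives $u\gtrsim u(t_j,r_j)$ on $\Gamma_j$. By \eqref{upper}, $u\ge\kappa(\lambda_+-\lambda_-)p$ on $\Gamma_j$, with $\kappa>0$ independent of $j$. By the maximum principle this holds throughout $Q_{R_j/2}$. Thus
\[
\operatorname*{osc}_{Q_{R_j/2}}\frac yp\le(1-\kappa)\operatorname*{osc}_{Q_{2K_0R_j}}\frac yp .
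\]
Letting $j\to\infty$, we see that the oscillation on $Q_R$ tends to zero with $R$.
\end{proof}

Now let $M^\eps$ be a global solution with sensitivity $e^{\eps W}$ and datum $e^{\eps g}c_0$. Fix $t\in(0,T)$. For small $\eps$, $M^\eps$ is classical on $[0,t]$ by Corollary~\ref{cor:basic}. Since $P(t)\gtrsim\min(r^3,1)$, differentiability in $X$ gives, uniformly in $r$,
\begin{equation}\label{expand}
M^\eps(t)=M(t)+\eps Y(t)+o(\eps)P(t).
\end{equation}
Here $(\partial_t-\mathcal L)Y=WMc$, and $Y(0)$ is the mass function of $gc_0$. Set $W_*:=W(T,0)$ and $Z:=Y+W_*M$.

\begin{lemma}\label{lem:Lambda}
The limit $\Lambda(W,g):=\lim_{(t,r)\to(T,0)}Z/P$ exists. It is linear and positive, and it has the normalization and the bound stated in Theorem~\ref{thm:select}. Moreover $\Lambda(B,0)$ is a nondegenerate centered Gaussian variable.
\end{lemma}
\begin{proof}
By \eqref{source}, $|Z|\le(\|W\|_{L^\infty}+\|g\|_{L^\infty})P$. Also $(\partial_t-\mathcal L)Z=(W-W_*)Mc$. Given $\eta>0$, use a cutoff to write $W-W_*=f_1+f_2$, with $f_1=0$ on some $Q_R$ and $|f_2|\le\eta$. The contribution of $f_2$ to $Z/P$ is at most $\eta$ by \eqref{source}, and the rest has a limit by Lemma~\ref{lem:ratio}. So $\Lambda$ exists. It is clearly linear, and it is positive by the maximum principle. For $(W,g)=(1,0)$ and for $(W,g)=(0,1)$ we have $Z=P$.

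For $W$ depending only on time, the Riesz representation theorem gives $\Lambda(W,0)=\int W\,d\nu$, where $\nu$ is a probability measure on $[0,T]$. On $[0,T/2]$ we have $Mc\le CP$, and hence $P-M\le CtP$. If $|W|\le1$ and $W$ vanishes after a small time $\delta$, then $|Y|\le C\delta P$ at time $\delta$, and therefore at all later times. It follows that $\nu(\{0\})=0$. So $\Lambda(B,0)=\int_0^T\nu((t,T])\,dB_t$ has positive variance.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:select}}
Assume that $\gamma:=\Lambda(W,g)/4\ne0$. The solution $\widetilde M^\eps:=e^{\eps(W_*-\gamma)}M^\eps$ has sensitivity $\widetilde\chi:=e^{\eps(W-W_*+\gamma)}$. Define
\[
(M_1,\chi_1,M_2,\chi_2):=\begin{cases}(M^+,1,\widetilde M^\eps,\widetilde\chi)&\text{if }\gamma>0,\\(\widetilde M^\eps,\widetilde\chi,M^-,1)&\text{if }\gamma<0.\end{cases}
\]
We will show that $M_1\le M_2+O(\eps)$ on an interval $[T-\delta,T+\delta]$ independent of $\eps$.

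\emph{Step 1: ordering near the origin.}
Choose $R$ small, so that $Z/(\gamma P)\ge2$ on $Q_R$, and $|W-W_*|\le|\gamma|/4$ for $|t-T|\le R^2$, $r\le R$. For such $t$ and small $\eps$,
\begin{equation}\label{gap}
\chi_2-\chi_1\ge\eps|\gamma|/2\quad\text{for }r\le R,\qquad|\chi_2-\chi_1|\le C\eps\quad\text{for all }r.
\end{equation}
By \eqref{expand}, $\widetilde M^\eps=M+\eps(Z-\gamma M)+o(\eps)P$ at any fixed time $t_0\in[T-R^2,T)$. Since $M\le P$, we have $(Z-\gamma M)/\gamma\ge P$ on $Q_R$. For $r\ge R$, both $Z$ and $P$ are bounded up to time $T$ by Lemma~\ref{lem:ratio}. Hence there is $C_0>0$, \emph{independent of $t_0$}, such that
\begin{equation}\label{init}
M_1(t_0)\le M_2(t_0)+C_0\eps\mathbf 1_{\{r\ge R\}}\qquad\text{for }\eps<\eps_0(t_0).
\end{equation}

For $r\ge R/2$ and $t$ near $T$, the functions $M_1$ and $\partial_rM_1$ are bounded and equicontinuous, uniformly in $\eps$. Their limits coincide with $M$ and $M_r$ up to time $T$, and $c(T)>0$ on $[R/2,R]$ by \eqref{typeI}. So there are $\kappa>0$ and $\delta_0\in(0,R^2)$ such that, for small $\eps$,
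\begin{equation}\label{pos}
r^{-2}M_1\partial_rM_1\ge\kappa\qquad\text{for }|t-T|\le\delta_0,\quad R/2\le r\le R .
\end{equation}

\emph{Step 2: absorbing the far field.}
Fix a smooth nondecreasing $\psi$ that vanishes exactly on $[0,R/2]$ and equals $1$ on $[R,\infty)$. Let $h:=C_0\eps e^{k(t-t_0)}\psi(r)$ and $t_0:=T-\delta$. Here $k$ is chosen below, and then $\delta\le\delta_0$ is chosen so that $e^{2k\delta}\le2$. Since $hh_r\ge0$, on $[T-\delta,T+\delta]$ we have
\[
\mathcal N_{\chi_2}[M_1-h]-\partial_t(M_1-h)\ge(\chi_2-\chi_1)\frac{M_1\partial_rM_1}{r^2}+C_0\eps e^{k(t-t_0)}\Big(k\psi-C_1(\psi+|\psi'|+|\psi''|)\Big),
\]
with $C_1$ independent of $k$, $\delta$ and $\eps$. We check that the right-hand side is nonnegative for large $k$.

For $r\le R/2$ this follows from \eqref{gap}. For $r\ge R$ the right-hand side is at least $\eps(C_0(k-C_1)-C)$. On $[R/2,R]$ the first term is at least $\eps|\gamma|\kappa/2$, by \eqref{gap} and \eqref{pos}. There the negative part of the last bracket tends to zero uniformly as $k\to\infty$, because $\psi'$ and $\psi''$ vanish where $\psi$ does.

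So $M_1-h$ is a subsolution for $\chi_2$. By \eqref{init} and Proposition~\ref{prop:strict}, $M_1\le M_2+2C_0\eps$ on $[T-\delta,T+\delta]$ for all small $\eps$.

\emph{Step 3: passing to the limit.}
By compactness, every sequence $\eps\downarrow0$ has a subsequence along which $M^\eps$ converges to a global solution $M^0$ with $\chi\equiv1$ and datum $c_0$. In particular $M^-\le M^0\le M^+$. By Step 2, $M^0=M^\pm$ on $[0,T+\delta]$ if $\pm\gamma>0$.

It remains to remove the dependence of $\delta$ on $(W,g)$. If $\gamma>0$, then $M^0=M^+$ for all times, by Proposition~\ref{prop:max} and Corollary~\ref{cor:basic}. Suppose $\gamma<0$ and apply Proposition~\ref{prop:min}. If $T^*=T$, set $T':=\infty$. Otherwise let $T'$ be the first exceptional time after $T$, or $T^*$ if there is none. On $(T,T')$, the solution $c^-$ has an atom in the first case, and is bounded locally in time in the second. In both cases Corollary~\ref{cor:basic} gives $M^0=M^-$ on $[0,T')$.\qed

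\subsection{Proof of Theorem~\ref{thm:main}}
Proposition~\ref{prop:threshold} provides $m_*$ and shows that $c_0=m_*\varphi$ blows up in finite time. For $\theta<1$ the solution $M^\theta$ is global and classical. So $T^*=\infty$ and $M^-\le80r$. In particular $c^-$ has no atom, and $c^-\le3M^-/r^3\le240r^{-2}$ by radial monotonicity. Propositions~\ref{prop:max} and~\ref{prop:min}, together with the persistence of atoms, give the rest of $i$) and also $iii$).

Almost surely $B\in\mathscr W$, and $\Lambda:=\Lambda(B,0)\ne0$ by Lemma~\ref{lem:Lambda}. The time $T'$ in the proof of Theorem~\ref{thm:select} is the second singular time of $c^-$. We apply that theorem to $e^{-\eps B}c^\eps$, with $W=B$ and $g=0$. Since $e^{\eps B}\to1$ locally uniformly, we obtain the convergence in $ii$). Finally $\mathbb P(\Lambda>0)=\mathbb P(\Lambda<0)=1/2$, again by Lemma~\ref{lem:Lambda}.\qed

\end{document}
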